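\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Free malleability and the free group factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study to what extent the free group factor is determined by the rotations of its free powers. Popa asked whether a II$_1$ factor $M$ must be a free group factor if the flip of $M*M$ is connected to the identity. We show that the answer is no: there is a continuum of non-amenable II$_1$ factors, none of them a free group factor, whose flip lies in a circle of automorphisms. We also show that the answer is yes if the two circles which then act on $M*M*M$ generate an action of $SO(3)$. This gives an intrinsic characterization of the free group factor and, more generally, of the algebras generated by operator-valued semicircular systems.
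\end{abstract}

\maketitle

\section*{Introduction}

The towers of factors that Guionnet, Jones and Shlyakhtenko \cite{gjs1,gjs2} attached to a planar algebra are built from a semicircular trace, and in finite depth they consist of interpolated free group factors. Curran, Dabrowski and Shlyakhtenko \cite{cds} considered other traces on the same graded algebras. For general free Gibbs states they used the free difference quotient to show, following \cite{di}, that the resulting factors share several properties of $L(\F_n)$, such as fullness and the failure of $L^2$-rigidity. They could identify the isomorphism class only near the quadratic potential, where free transport \cite{gsh,nelson} supplies semicircular generators. The underlying difficulty is that one would like to recognize a free group factor from its deformations, without being handed its generators.

The question has become sharper with OpenAI's proof \cite{openai} that all free group factors are isomorphic (see also \cite{sh:iso}). There is now a single object to characterize. The model for such a characterization is Connes' theorem \cite{connes} that the hyperfinite factor $\mc R$ is the only separable II$_1$ factor whose tensor flip is approximately inner. If $M$ is generated by a semicircular system, then rotating two free copies of that system gives Popa's malleable deformation of $M*M$ \cite{popa:icm}, whose derivative is the free difference quotient. Popa asked whether this is characteristic (see \cite{popa:problems}). If the free flip is path connected to the identity in $\mathrm{Aut}(M*M)$, or if a one-parameter group of automorphisms carries the first copy of $M$ onto the second, must $M$ be a free group factor? We will see that $\mc R$ has both properties, so the question is really about non-amenable factors.

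In this paper we show that two copies of $M$ do not suffice and that three do. Theorem \ref{thm:main} gives a continuum of non-amenable II$_1$ factors $P$, none of them a free group factor, such that the flip of $P*P$ lies in a continuous action of $SO(2)$. This answers both forms of Popa's question in the negative. On the other hand, a circle action on $M*M$ gives two circle actions on $M*M*M$. Theorem \ref{thm:three} says that if these satisfy the relations of $SO(3)$, then $M$ is generated by a semicircular system. That theorem holds with amalgamation, so it also characterizes the operator-valued semicircular algebras which underlie \cite{gjs2,cds}. It is in the spirit of the characterizations of Gaussian and semicircular variables by rotation invariance \cite{freedman,nica,curran}, but here no variables are given in advance.

Our examples come from a factor $Q$ which satisfies $Q*L\Z\cong L(\F_2)$ and has finite 1-bounded entropy in the sense of Jung and Hayes \cite{jung,hayes}. The starting point is the key idea of \cite{openai}: a trace-preserving flow driven by a small cocycle can store a free generator in a long word in the other generators. Related flows appear in \cite{voi:cyc,sh:lower}, and were used for free complementation in \cite{sh:fuchsian}. We need an efficient form of this idea, in which the number of generators is almost halved while word lengths are only squared. We obtain it by placing the words on a graph of large girth and taking for the cocycle the Green function of a biregular tree. The product of the number of generators and the logarithm of the word length then stays bounded, and this product bounds the entropy.

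The paper is organized in four sections. In \S\ref{sec:rot} we prove the three-copy theorem and reduce the two-copy problem to the construction of $Q$. Section \ref{sec:flow} contains the flow and its estimates. In \S\ref{sec:group} we iterate the flow to construct $Q$ as a group factor, and in \S\ref{sec:entropy} we bound its entropy.

\section{Rotations of free products}\label{sec:rot}

\subsection{Background}
All von Neumann algebras are tracial with separable predual, and all automorphisms preserve the trace. For an inclusion $B\subset M$, let $M^{(n)}$ be the free product over $B$ of $n$ copies $M_1,\dots,M_n$ of $M$. We write $\Gamma(H)$ for the algebra generated by the free semicircular system over a real Hilbert space $H$.

\begin{definition}
A \emph{rotation} of $M$ over $B$ is a continuous action $\alpha$ of $SO(2)=\R/2\pi\Z$ on $M^{(2)}$ which fixes $B$ pointwise and is such that $\alpha_{\pi/2}$ interchanges $M_1$ and $M_2$. It satisfies the \emph{Euler relations} if there is an action of $SO(3)$ on $M^{(3)}$ in which the rotations of the planes $(e_1,e_2)$ and $(e_2,e_3)$ act by $\alpha*\id$ and $\id*\alpha$. When $B$ is not mentioned, $B=\C$.
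\end{definition}

If $M$ is generated by $B$ and a $B$-valued semicircular system \cite{sh:aval}, then $O(n)$ acts on $M^{(n)}$ by rotating the $n$ copies of the system. So $M$ has a rotation satisfying the Euler relations.

We will use Voiculescu's inequality in the following form (see \cite{junge}). If $x_1,\dots,x_n$ are free over a subalgebra with expectation $E$, and $E(x_i)=0$, then
\begin{equation}\label{eq:voi}
\Big\|\sum x_i\Big\|\le \max\|x_i\|+\Big\|\sum E(x_i^*x_i)\Big\|^{1/2}+\Big\|\sum E(x_ix_i^*)\Big\|^{1/2}.
\end{equation}

\subsection{Three copies}
In this subsection $\alpha$ is a rotation of $M$ over $B$ satisfying the Euler relations. The first lemma rests on a known presentation of $SO(n)$ (see \cite{ghkw}), whose short proof we include.

\begin{lemma}
For each $n$ there is an action $g\mapsto\alpha_g$ of $SO(n)$ on $M^{(n)}$ in which the rotations of the plane $(e_i,e_{i+1})$ act by $\alpha$ on $M_i\vee M_{i+1}$ and fix the other copies.
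\end{lemma}

\begin{proof}
Let $\Sigma_n$ be the group generated by circle groups $A_1,\dots,A_{n-1}$, subject to $[A_i,A_j]=1$ for $|i-j|\ge2$ and to the relations that $A_i,A_{i+1}$ satisfy in $SO(3)$. It acts on $M^{(n)}$, so it suffices to show that the natural surjection $\Sigma_n\to SO(n)$ is injective. We write $\Sigma_m$ also for its image in $\Sigma_n$.

We claim that $\Sigma_n=\Sigma_{n-1}A_{n-1}\Sigma_{n-1}$. This is clear for $n=2$. By induction and the existence of Euler angles,
\[
A_{n-1}\Sigma_{n-1}A_{n-1}=\Sigma_{n-2}A_{n-1}A_{n-2}A_{n-1}\Sigma_{n-2}=\Sigma_{n-2}A_{n-2}A_{n-1}A_{n-2}\Sigma_{n-2}.
\]
So $\Sigma_{n-1}A_{n-1}\Sigma_{n-1}$ is closed under products, and the claim follows. If $hah'$, with $h,h'\in\Sigma_{n-1}$ and $a\in A_{n-1}$, fixes $e_n$, then $a=1$. Hence the kernel lies in $\Sigma_{n-1}$, and it is trivial by induction.
\end{proof}

The stabilizer of $e_1$ fixes $M_1$ pointwise. So for a unit vector $v=ge_1\in\R^n$ we have a well-defined embedding $\iota_v=\alpha_g|_{M_1}:M\to M^{(n)}$, and these embeddings are compatible as $n$ grows. Quarter turns permute the $M_i$ as they permute the coordinate axes. It follows that $\iota_{e_i}(M)=M_i$, and that $\iota_v(M)\subset M_i\vee M_j$ when $v$ lies in the plane $(e_i,e_j)$. By invariance there are self-adjoint $B$-bimodular contractions $P_r$ of $L^2(M)$, weakly continuous in $r\in[-1,1]$, with
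\begin{equation}\label{eq:kernel}
\langle\iota_v(x),\iota_w(y)\rangle=\langle P_{\langle v,w\rangle}x,y\rangle .
\end{equation}
Equivalently, $E_{\iota_w(M)}\circ\iota_v=\iota_w\circ P_{\langle v,w\rangle}$. Below we write $r'=\sqrt{1-r^2}$.

\begin{lemma}\label{lem:grading}
There is an orthogonal decomposition $L^2(M)=\bigoplus_{k\ge0}H_k$ into $B$-bimodules with $H_0=L^2(B)$ and $P_r=r^k$ on $H_k$. The space $H_1\cap M$ is dense in $H_1$, and its self-adjoint elements form a $B$-valued semicircular system.
\end{lemma}

\begin{proof}
Take $v=re_1+r'e_2$ and $w=se_1+s'e_3$. Since $M_1\vee M_2$ and $M_1\vee M_3$ form a commuting square over $M_1$, \eqref{eq:kernel} gives $P_{rs}=P_rP_s$. Also $P_0=E_B$. For each $x$, the kernel $\langle P_{\langle v,w\rangle}x,x\rangle$ is positive definite on spheres of every dimension. By Schoenberg's theorem \cite{schoenberg}, $\langle P_rx,x\rangle=\sum_{k\ge0} a_kr^k$ with $a_k\ge0$. So the generator of the semigroup $P_{e^{-t}}$ has its spectral measure on the non-negative integers, which gives the decomposition.

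Let $a\in M$ with $E_B(a)=0$, and let $v=n^{-1/2}(e_1+\dots+e_n)$. Then
\[
\iota_v\big(\sqrt n\,P_{1/\sqrt n}\,a\big)=E_{\iota_v(M)}\Big(n^{-1/2}\sum_i\iota_{e_i}(a)\Big),
\]
which has norm at most $3\|a\|$ by \eqref{eq:voi}. As $n\to\infty$, $\sqrt nP_{1/\sqrt n}a$ converges in $L^2$ to the component of $a$ in $H_1$. So this component is bounded, and $H_1\cap M$ is dense in $H_1$.

For $x\in H_1$, \eqref{eq:kernel} shows that $\|\iota_v(x)-\sum_i v_i\iota_{e_i}(x)\|_2=0$ for every unit vector $v$. Thus any family in $H_1\cap M$ has the same $B$-valued distribution as the normalized sum of $n$ free copies of itself. The operator-valued central limit theorem \cite{speicher} completes the proof.
\end{proof}

\begin{theorem}\label{thm:three}
The algebra $M$ has a rotation over $B$ satisfying the Euler relations if and only if it is generated by $B$ and a $B$-valued semicircular system.
\end{theorem}

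\begin{proof}
One direction was noted above. For the other, let $M'=W^*(B,H_1\cap M)$; we must show that $M'=M$. Identify $M^{(2)}$ with $M*_BM$ by means of $\iota_{e_1}$ and $\iota_{e_2}$. The subalgebra $M'*_BM'$ is $\alpha$-invariant, because $\iota_v(x)$ is linear in $v$ for $x\in H_1$. Hence $P_r$ preserves $L^2(M')$ and commutes with $E_{M'}$.

Suppose that $M'\ne M$. Let $k\ge2$ be the least integer with $H_k\not\subset L^2(M')$, and choose a unit vector $x\in H_k$ orthogonal to $M'$. Put $v=(e_1+e_2)/\sqrt2$ and $\xi=\iota_v(x)$. By invariance, $\xi$ is orthogonal to $M'*_BM'$.

The space $L^2(M*_BM)$ is the sum of $L^2(B)$ and of the alternating tensor products of the $H_j$, $j\ge1$. It is bigraded by the total degrees $(j,l)$ in the two copies, and $P_r*P_s$ acts on the $(j,l)$ component by $r^js^l$. Let $g\in SO(4)$ send $e_1$ to $re_1+r'e_3$ and $e_2$ to $se_2+s'e_4$. Since $M^{(4)}=(M_1\vee M_3)*_B(M_2\vee M_4)$, the compression of $\alpha_g$ to $L^2(M^{(2)})$ is $P_r*P_s$. Therefore
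\[
\sum_{j,l}r^js^l\|\xi_{j,l}\|_2^2=\langle\iota_{gv}(x),\iota_v(x)\rangle=\Big(\frac{r+s}2\Big)^k,
\]
and $\xi_{1,k-1}\neq0$. But this component involves only spaces $H_j$ with $j<k$, so it lies in $L^2(M'*_BM')$. This contradicts the orthogonality of $\xi$.
\end{proof}

\begin{corollary}
A II$_1$ factor is a free group factor if and only if it has a rotation satisfying the Euler relations.
\end{corollary}

\subsection{Two copies}
Without the Euler relations, a rotation can be obtained from much less. The next proof uses Dykema's method of passing to a corner \cite{dykema}, keeping track of a grading.

\begin{proposition}\label{prop:flip}
Let $Q$ be a II$_1$ factor with $Q*L\Z\cong L(\F_2)$, and let $P=M_2(Q)$. Then $P$ has a rotation $\alpha$ such that $\alpha_{\pi/2}$ is the flip of $P*P$.
\end{proposition}

\begin{proof}
Let $\mc M=P*W^*(z)$, where $z$ is a self-adjoint unitary of trace zero. Let $\gamma$ be the automorphism fixing $P$ and sending $z$ to $-z$. Then $\mc M^\gamma=P\vee zPz\cong P*P$, and the flip is $\Ad z$.

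Let $e_{ij}$ be the matrix units of $P$, and let $c=e_{11}ze_{11}$. By the standard description of two free projections of trace $\frac12$, the operator $c$ has the arcsine law on $[-1,1]$. Moreover $W^*(e_{11},z)=M_2(W^*(c))$, with matrix units $w_{ij}$ such that $w_{ii}=e_{ii}$ and $z=\left(\begin{smallmatrix}c&c'\\c'&-c\end{smallmatrix}\right)$, where $c'=\sqrt{1-c^2}$. Put $v=w_{12}e_{21}$.

The algebras $P$ and $W^*(e_{11},z)$ are free over $\C e_{11}+\C e_{22}$. Take a reduced word in $v^{\pm1}$ and centered elements of $Q$ and $W^*(c)$. Substituting for $v$ and merging neighbors from the same algebra turns it into an alternating product of elements with zero expectation. So $v$ is a Haar unitary and
\[
\mc M=M_2\otimes\big(Q*W^*(v)*W^*(c)\big),\qquad \gamma(c)=-c,\quad\gamma(v)=-v .
\]
Let $\epsilon=\operatorname{sign}(c)$ and $u=\epsilon v$. Then $u$ is a $\gamma$-fixed Haar unitary, and it may replace $v$ in this decomposition. Put $\tilde Q=Q*W^*(u)\cong\Gamma(\R^2)$. Since $\epsilon$ is centered and independent of $|c|$,
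\[
\mc M^\gamma=M_2\otimes\big(\tilde Q*\epsilon\tilde Q\epsilon*W^*(|c|)\big),\qquad
z=\begin{pmatrix}1&0\\0&u^*\end{pmatrix}\epsilon\begin{pmatrix}|c|&c'\\c'&-|c|\end{pmatrix}\begin{pmatrix}1&0\\0&u\end{pmatrix}.
\]
The middle matrix is a reflection with entries in $W^*(|c|)$. Hence $z$ is conjugate to $\diag(1,-1)\otimes\epsilon$ by a unitary of $\mc M^\gamma$. So the flip of $P*P$ is conjugate to $\Ad\diag(1,-1)\otimes(\theta*\id)$, where $\theta$ is the flip of $\Gamma(\R^2)*\Gamma(\R^2)=\Gamma(\R^2\oplus\R^2)$.

Let $\theta_t$ be the automorphism induced by the identity on the diagonal copy of $\R^2$ and the rotation by $2t$ on the antidiagonal copy. Then $\theta_{\pi/2}=\theta$, and $\Ad\diag(1,e^{2it})\otimes(\theta_t*\id)$ gives the required action.
\end{proof}

Since $\mc R*L\Z\cong L(\F_2)$ \cite{dykema}, the proposition applies to $Q=\mc R$. The rest of the paper is devoted to finding non-amenable examples other than the free group factor.

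\section{Eliminating generators}\label{sec:flow}

\subsection{Graphs and substitutions}
Let $X=W\sqcup Y\sqcup Z$ be a countable set of letters, $F(X)$ the free group on $X$, and $N=L(F(X))$. For $A\subset X$, let $|g|_A$ be the number of letters from $A^{\pm1}$ in the reduced word $g$. Define the \emph{energy} of $a=\sum a_gg\in L^2(N)$ by
\[
\mc E_A(a)=\sum_g|g|_A\,|a_g|^2=\sum_{x\in A}\|\partial_xa\|_2^2 .
\]
Here $\partial_x$ is the closure of the derivation into $L^2(N\otimes N^{op})$ which sends $x$ to $1\otimes x$ and kills the other letters. As usual, $(a\otimes b)\#V=aVb$.

Let $2\le q<p$ and $\kappa=(q-1)/(p-1)$. A \emph{$(p,q)$-graph} is a bipartite multigraph on $Y\sqcup Z$ in which each $y\in Y$ has degree $q$, each $z\in Z$ has degree $p$, and the edges at each $z$ are linearly ordered. If $y_1,\dots,y_p$ are the neighbors of $z$ in order, put $w_z=y_1\cdots y_p$. Define an endomorphism $f$ and an automorphism $\sigma$ of $F(X)$, both fixing $W\cup Y$, by
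\[
f(z)=w_z,\qquad\sigma(z)=zw_z .
\]
For a finite set $T\subset Y\sqcup Z$, we call the graph \emph{$\Delta$-sparse at $T$} if it has no cycle of length at most $\Delta$ and distinct points of $T$ are at distance greater than $\Delta$.

\subsection{The flow}
Fix $r\ge1$ and a $(p,q)$-graph with no cycle of length at most $4r+4$. Put $u(z,y_l)=y_1\cdots y_{l-1}$ and $u(y_l,z)=u(z,y_l)^{-1}$. For vertices $x,x'$ at distance at most $2r+2$, let $u(x,x')$ be the product of these elements along the geodesic from $x$ to $x'$. Write $z=e^{iS_z}$ with $S_z$ uniformly distributed on $[-\pi,\pi]$, so that $\tau(S_z)=0$ and $\|S_z\|_2^2=\pi^2/3<4$. Let
\[
\gamma_j=\frac1p\Big(\frac{-1}{p-1}\Big)^j,\qquad
V_y=\sum_{j=0}^r\gamma_j\sum_{\dist(y,z)=2j+1}\Ad u(y,z)(S_z).
\]
Let $\mc A\subset N$ be the algebraic free product of $\C F(W\sqcup Y)$ and the algebras $\C[S_z]$. Let $D$ be the $*$-derivation of $\mc A$ with $Dy=iV_yy$ for $y\in Y$, which kills $W$ and all the $S_z$.

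\begin{lemma}\label{lem:green}
We have $\|V_y\|_2^2\le4/(p-q)$ and $Dw_z=i(S_z+\eta_z)w_z$, where
\[
\eta_z=\gamma_r\sum_{\dist(z,z')=2r+2}\Ad u(z,z')(S_{z'}),\qquad\|\eta_z\|_2^2\le4\kappa^r .
\]
\end{lemma}

\begin{proof}
By the Leibniz rule, $Dw_z=i\sum_l\Ad u(z,y_l)(V_{y_l})\,w_z$. The sum is a combination of the elements $\Ad u(z,z')(S_{z'})$. The coefficient for $z'=z$ is $p\gamma_0=1$. If $\dist(z,z')=2j>0$, then one neighbor of $z$ is at distance $2j-1$ from $z'$ and the other $p-1$ are farther away. So the coefficient is $\gamma_{j-1}+(p-1)\gamma_j=0$ for $j\le r$, and it is $\gamma_r$ for $j=r+1$.

Terms belonging to different points of $Z$ are orthogonal. There are $q(p-1)^j(q-1)^j$ points at distance $2j+1$ from $y$, and $p(q-1)^{r+1}(p-1)^r$ points at distance $2r+2$ from $z$. Hence $\|V_y\|_2^2\le4qp^{-2}\sum_j\kappa^j\le4/(p-q)$ and $\|\eta_z\|_2^2\le4\kappa^r$.
\end{proof}

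The flow in the next lemma is of the type introduced in \cite{openai}.

\begin{lemma}\label{lem:flow}
We have $\tau\circ D=0$. There is a one-parameter group $\psi_t$ of automorphisms of $N$, and a number $t_0>0$ depending only on $p,q,r$, such that
\begin{equation}\label{eq:series}
\psi_t(a)=\sum_{k\ge0}\frac{t^k}{k!}D^ka\qquad(a\in\mc A,\ |t|<t_0).
\end{equation}
The series converges in operator norm and in energy. The rate of convergence is bounded in terms of $p,q,r,t$ and the lengths and coefficients of the monomials in $a$.
\end{lemma}

\begin{proof}
The elements $S_{g,z}=gS_zg^{-1}$, with $g\in F(W\sqcup Y)$ and $z\in Z$, are free. The algebra $\mc A$ is spanned by the products $bg$, where $b$ is a polynomial in these elements, and $\tau(bg)=0$ for $g\ne1$. We have $Dg=iV(g)g$, where $V(g)$ is a real linear combination of the $S_{h,z}$. So $\tau(D(bg))=0$ for $g\neq1$.

Also $DS_{g,z}=i[V(g),S_{g,z}]$. Thus on $b$, the derivation $D$ agrees with a finite linear combination of derivations which send one variable $S$ to $i[S',S]$, for another variable $S'$, and kill all the other variables. Each of these generates the group which conjugates $S$ by $e^{itS'}$ and fixes the other variables. That group preserves the joint distribution, so $\tau(Db)=0$.

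Applying $D$ to a letter gives monomials of length at most $c+1$ whose coefficients have absolute sum at most $C$, where $c$ and $C$ depend only on $p,q,r$. If $a$ is a monomial of length $d$, then $D^ka$ therefore consists of monomials of length at most $d+kc$, with coefficients of absolute sum at most $C^kd(d+c)\cdots(d+(k-1)c)$. A monomial of length $e$ has norm at most $\pi^e$ and energy at most $(e\pi^e)^2$. This gives the convergence, with $t_0=(Cc\pi^c)^{-1}$.

The sum is a trace-preserving $*$-homomorphism on $\mc A$, so it extends to $N$. By absolute convergence, $\psi_s\psi_t=\psi_{s+t}$ for $|s|+|t|<t_0$. Hence the $\psi_t$ extend to a one-parameter group.
\end{proof}

We now define an automorphism of $N$ by
\[
\phi=\sigma^{-1}\circ\psi_1 .
\]
If a group acts on $X$ preserving $W$, $Y$, $Z$ and the ordered graph, then it commutes with $f$ and $\phi$.

\subsection{Displacement}
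The next lemma says that, after applying $\phi$, the letters of $Z$ can be replaced by the words $w_z$ at small cost.

\begin{lemma}\label{lem:displace}
Assume that the graph is $(4r+4)$-sparse at $T$. Then $f$ is injective on $F(W\sqcup T)$, and for $a\in\C F(W\sqcup T)$ we have $\mc E_Y(f(a))\le p\,\mc E_{Y\cup Z}(a)$ and
\[
\|\phi(f(a))-a\|_2^2\le\frac{4\,\mc E_Y(a)}{p-q}+4\kappa^r\mc E_Z(a).
\]
\end{lemma}

\begin{proof}
Let $\sigma_s:F(X)\to U(N)$ be the homomorphism which fixes $W\cup Y$ and sends $z$ to $e^{isS_z}w_z$. Then $\sigma_0=f$ and $\sigma_1=\sigma$. The images of the letters of $W\sqcup T$ are Haar unitaries built from disjoint sets of letters, so $\sigma_s$ preserves the trace on $F(W\sqcup T)$. In particular $f$ is injective there, and the first inequality follows by counting letters.

Put $\rho_t=\psi_t\circ\sigma_{1-t}$, so that $\|\phi(f(a))-a\|_2=\|\rho_1(a)-\rho_0(a)\|_2$. Fix $t$, and for $z\in Z$ let $V_z=\Ad e^{i(1-t)S_z}(\eta_z)$. By Lemma \ref{lem:green}, $\dot\rho_t(x)=i\psi_t(V_x\,\sigma_{1-t}(x))$ for every $x\in Y\cup Z$. Therefore
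\[
\dot\rho_t(a)=i\psi_t\Big(\sum_{x\in T}(\sigma_{1-t}\otimes\sigma_{1-t})(\partial_xa)\,\#\,V_x\Big).
\]
Let $N_0=L(F(W\cup Y\cup T))$, which contains $\sigma_{1-t}(F(W\sqcup T))$. For $x\in T$, the element $V_x$ is a linear combination of conjugates of variables $S_{z'}$ by unitaries of $N_0$. By sparseness these $z'$ lie outside $T$, and each $z'$ occurs only once in the whole family $(V_x)_{x\in T}$.

The variables $S_{z'}$ are centered, and free from each other and from $N_0$. So the maps $\xi\mapsto\xi\#S_{z'}/\|S_{z'}\|_2$ are isometries on $L^2(N_0\otimes N_0^{op})$ with orthogonal ranges. This gives
\[
\|\dot\rho_t(a)\|_2^2=\sum_{x\in T}\|\partial_xa\|_2^2\,\|V_x\|_2^2 .
\]
Now apply Lemma \ref{lem:green} and integrate.
\end{proof}

\subsection{Growth of energy}
We also need to control $\phi^{-1}$. The important feature of the next bound is that it depends only on the ratio $q/p$, and not on the length of the words or on $r$.

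\begin{lemma}\label{lem:energy}
There is an absolute constant $C_0$ with the following property. If the graph is a forest, then for $a\in L^2(N)$ and $|t|\le1$,
\[
\mc E_Y(\psi_t(a))\le\exp\Big(C_0\Big(\frac p{p-q}\Big)^3\Big)\,\mc E_Y(a).
\]
\end{lemma}

\begin{proof}
Let $\omega_y$ be the vector $1\otimes1$ in the $y$-th summand of $\bigoplus_Y\mc A\otimes\mc A^{op}$, and let $\partial a=\sum_y\partial_ya\#\omega_y$. Let $\tilde D=D\otimes1+1\otimes D$ on each summand. It is skew-symmetric, since $\tau\circ D=0$. Evaluating the derivation $\partial D-\tilde D\partial$ on generators, we find
\[
\partial Da=\tilde D\partial a+i\sum_y\partial_ya\,\#\,[V_y,\omega_y]+i\sum_y\partial_ya\,\#\,\partial V_y .
\]
The first two terms have purely imaginary inner product with $\partial a$. So if $J$ is the matrix $(\partial_{y'}V_y)_{y,y'}$ over $N\otimes N^{op}$, then
\[
|\operatorname{Re}\langle\partial Da,\partial a\rangle|\le\|J\|\,\mc E_Y(a)\qquad(a\in\mc A).
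\]
By \eqref{eq:series} and Gronwall's inequality, $\mc E_Y(\psi_ta)\le e^{2\|J\||t|}\mc E_Y(a)$ for $a\in\mc A$ and $|t|<t_0$. Since $\mc A$ is a core for the closed form $\mc E_Y$, this extends to all $a$, and then by the group law to all $t$. It remains to estimate $\|J\|$.

\smallskip
\emph{Reduction to scalar matrices.} In a forest we can write $u(x,x')=t_x^{-1}t_{x'}$ with $t_x\in F(Y)$. For an edge $e$ joining $z$ to $y$, let $\Pi(e,y')=1$ if $y'$ precedes $y$ in $w_z$, and $\Pi(e,y')=0$ otherwise. The Leibniz rule along the geodesic $[y,z]$ gives
\[
(\partial u(y,z))\,u(y,z)^{-1}=\sum_{y'}m(y,z,y')\Ad(t_y^{-1}t_{y'})(\omega_{y'}),\qquad m(y,z,y')=\sum_{e\in[y,z]}\pm\Pi(e,y'),
\]
where the sign records the direction in which $e$ is crossed. Put $\tilde S_z=t_zS_zt_z^{-1}$. Put $A_z(y,y')=\gamma_jm(y,z,y')$ if $\dist(y,z)=2j+1\le2r+1$, and $A_z(y,y')=0$ otherwise. Then
\[
\Ad t_y(\partial V_y)=\sum_{z,y'}A_z(y,y')\,[\Ad t_{y'}(\omega_{y'}),\tilde S_z].
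\]
So $J$ is unitarily equivalent to $\sum_zA_z\otimes(1\otimes\tilde S_z-\tilde S_z\otimes1)$. Each entry of this matrix is a finite sum, and the $\tilde S_z$ are free and centered. Applying \eqref{eq:voi} to finite corners gives
\[
\|J\|\le4\pi\Big(\Big\|\sum_zA_z^*A_z\Big\|^{1/2}+\Big\|\sum_zA_zA_z^*\Big\|^{1/2}\Big).
\]

\emph{Sphere operators.} Let $\mu=(p-1)(q-1)$, and let $\Xi_j:\ell^2(Z)\to\ell^2(Y)$ sum a function over the sphere of radius $2j+1$. As in Haagerup's inequality \cite{haagerup},
\begin{equation}\label{eq:sphere}
\|\Xi_j\|\le(2j+2)\sqrt p\,\mu^{j/2}.
\end{equation}
To see this, orient each tree towards an end. A geodesic from $y$ to $z$ goes up for $i$ steps and then down for $2j+1-i$ steps. For fixed $i$, the corresponding operator is dominated entrywise by a direct sum of all-ones matrices, one for each top vertex. The rows and columns are the descendants of that vertex at the two depths, so each matrix has at most $p\mu^j$ entries. Summing over the $2j+2$ values of $i$ gives \eqref{eq:sphere}.

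\smallskip
\emph{The column norm.} For each position $l\le p$, the part of $\Pi$ on the $l$-th edges is dominated entrywise by $\Xi_0^*$. Hence $\|\Pi\|^2\le p\cdot4p$. A given edge occurs in a given position of at most $\mu^j$ geodesics of length $2j+1$ from $Y$ to $Z$. By the Cauchy--Schwarz inequality, for $\xi\in\ell^2(Y)$,
\[
\sum_z\|A_z\xi\|^2\le\sum_j\gamma_j^2(2j+1)^2\mu^j\|\Pi\xi\|^2\le4\sum_j(2j+1)^2\kappa^j\,\|\xi\|^2 .
\]

\emph{The row norm.} If $\dist(y,z)=2j+1$, the vector $m(y,z,\cdot)$ has $\ell^2$-norm at most $(2j+1)\sqrt p$. Let $\xi_z\in\ell^2(Y)$ and put $\zeta(z)=\|\xi_z\|$. Then $|\sum_zA_z\xi_z|\le\sum_j|\gamma_j|(2j+1)\sqrt p\,\Xi_j\zeta$ pointwise. By \eqref{eq:sphere},
\[
\Big\|\sum_zA_zA_z^*\Big\|^{1/2}\le\sum_j(2j+1)(2j+2)\kappa^{j/2}.
\]
Both norms are $O((1-\kappa)^{-3})$, and $1-\kappa\ge(p-q)/p$.
\end{proof}

\begin{lemma}\label{lem:inverse}
Fix $p,q,r,T$, an element $a\in\C F(W\sqcup T)$ and $\varepsilon>0$. There is a $\Delta$ such that, for every $(p,q)$-graph which is $\Delta$-sparse at $T$, some $b\in\C F(X)$ satisfies
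\[
\|\phi(b)-a\|_2<\varepsilon,\qquad\mc E_Y(b)\le p\exp\Big(C_0\Big(\frac p{p-q}\Big)^3\Big)\,\mc E_{Y\cup Z}(a).
\]
\end{lemma}

\begin{proof}
We have $\phi^{-1}(a)=\psi_{-1}(\sigma(a))$ and $\mc E_Y(\sigma(a))\le p\,\mc E_{Y\cup Z}(a)$. Write $\psi_{-1}=(\psi_{-1/n})^n$ with $1/n<t_0$. Replace each $z^{\pm1}$ in $\sigma(a)$ by a partial sum of $e^{\pm iS_z}$, and then each factor $\psi_{-1/n}$ in turn by a partial sum of \eqref{eq:series}. This produces $a'\in\mc A$ with $\|a'-\psi_{-1}(\sigma(a))\|<\varepsilon/3$. By Lemma \ref{lem:flow}, the number of terms needed does not depend on the graph. So there is a $\Delta_0$, also independent of the graph, such that $a'$ is determined by the ordered graph on the $\Delta_0$-neighborhood $U$ of $T$ and lies in $L(F(W\sqcup U))$.

Suppose that the graph is $\Delta$-sparse at $T$ with $\Delta\ge\max(2\Delta_0+2,4r+4)$. Form a forest by taking, for each point of $T$, a copy of the universal cover based at that point. Then $U$ is also the $\Delta_0$-neighborhood of the base points in this forest. Let $\tilde\psi_t$ be the flow of the forest, and let $b'$ be the conditional expectation of $\tilde\psi_{-1}(\sigma(a))$ onto $L(F(W\sqcup U))$.

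The element $a'$ approximates $\tilde\psi_{-1}(\sigma(a))$ within $\varepsilon/3$ as well, so $\|b'-a'\|_2<\varepsilon/3$. Deleting Fourier coefficients does not increase the energy, so $b'$ satisfies the energy bound by Lemma \ref{lem:energy}. Take for $b$ a finite part of the Fourier series of $b'$ with $\|b-b'\|_2<\varepsilon/3$.
\end{proof}

\section{A free factor of $L(\F_2)$}\label{sec:group}

\subsection{Invariant sparse graphs}
Let $\Lambda$ be Hall's universal group \cite{hall}. It is countable and locally finite, and if $A\le A'$ are finite groups, then every embedding of $A$ into $\Lambda$ extends to $A'$. It is infinite and simple, hence ICC, so $L\Lambda\cong\mc R$. We write $[n]=\{1,\dots,n\}$.

\begin{lemma}\label{lem:graph}
Let $K\le K'\le\Lambda'$ be finite subgroups of $\Lambda$. Let $p=nL$ and $q=mL[K':K]$, where $m,n,L$ are positive integers and $2\le q<p$. For every $\Delta$ there is a $\Lambda$-invariant $(p,q)$-graph on $Y=\Lambda/K'\times[n]$ and $Z=\Lambda/K\times[m]$ which is $\Delta$-sparse at
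\[
T=(\Lambda'/K'\times[n])\sqcup(\Lambda'/K\times[m]).
\]
\end{lemma}

\begin{proof}
Let $I=[m]\times[n]\times[L]$, and consider the multiple HNN extension $\langle\Lambda',\,g_e\ (e\in I)\mid[g_e,K]=1\rangle$. Call a word $k_0g_{e_1}^{\pm1}k_1\cdots g_{e_s}^{\pm1}k_s$, with $k_i\in\Lambda'$, reduced if it has no subword $g_e^{\pm1}kg_e^{\mp1}$ with $k\in K$. By Britton's lemma, reduced words with $s\ge1$ are nontrivial.

This group is virtually free, hence residually finite. So it has a finite quotient into which $\Lambda'$ injects and in which the finitely many reduced words with $1\le s\le\Delta$ stay nontrivial. Embed this quotient into $\Lambda$ over $\Lambda'$, and regard the $g_e$ as elements of $\Lambda$.

The set of edges is $\Lambda/K\times I$. For $e=(i,j,l)$, the edge $(\lambda K,e)$ joins $(\lambda K,i)\in Z$ to $(\lambda g_eK',j)\in Y$. This is well defined because $g_e$ commutes with $K$, and the degrees are $p$ and $q$. Order the edges at each point of $Z$ lexicographically by $(j,l)$.

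Consider a non-backtracking path of length $s\ge1$ between vertices represented by $\lambda$ and $\lambda'$. It expresses $\lambda^{-1}\lambda'$ as a word as above, with alternating signs and all $k_i\in K'$. This word is reduced, since a forbidden subword would mean that the path traverses an edge and returns along it. If the path is closed or has both ends in $T$, we may take $\lambda^{-1}\lambda'\in\Lambda'$ and absorb it into $k_s$. We get a trivial reduced word, so $s>\Delta$.
\end{proof}

\subsection{The inductive construction}
Let $b_k=4$ if $4$ divides $k$, and $b_k=2$ otherwise. Put $n_0=1$ and $n_{k+1}=b_kn_k/2+1$. Then $n_k$ is comparable to $2^{k/4}$. Choose finite subgroups $K_0<K_1<\cdots$ of $\Lambda$ with $[K_{k+1}:K_k]=b_k$, and set
\begin{gather*}
X_k=\Lambda/K_k\times[n_k],\qquad Z_k=\Lambda/K_{k+1}\times[n_{k+1}-1],\\
X=\bigsqcup_{k\ge0}(X_k\sqcup Z_k),\qquad W_k=\bigsqcup_{j<k}(X_j\sqcup Z_j).
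\end{gather*}
Let $N=L(F(X))$. The $\Lambda$-dimension of $\ell^2(X_k)$ is $d_k=n_k/|K_k|$. Since $d_{k+1}=\frac12d_k\big(1+\frac2{b_kn_k}\big)$ and $\sum1/n_k<\infty$, we have
\begin{equation}\label{eq:dk}
d_k\le C\,2^{-k}/|K_0|
\end{equation}
with $C$ absolute. We take $K_0$ so large that $\ell^2(X)$ has $\Lambda$-dimension at most $1$.

Next define integers $\beta_k=2n_{k+1}\lceil\exp(C_0(2n_{k+1})^3)\rceil$ and
\[
\ell_0=1,\qquad L_k=4^k\beta_k\ell_k,\qquad\ell_{k+1}=\beta_k^2L_k\ell_k .
\]
Then $\log\ell_{k+1}=2\log\ell_k+O(2^{3k/4})$, and so
\begin{equation}\label{eq:lk}
\log\ell_k=O(2^k).
\end{equation}

Enumerate $X$ and $\Lambda$, and abbreviate $\mc E_{X_k}$ to $\mc E_k$. For a finite group $\Lambda_k\ge K_{k+1}$ we write $T_k=\Lambda_k/K_k\times[n_k]\subset X_k$ and $\mathbb H_k=F(W_k\sqcup T_k)$.

\begin{proposition}\label{prop:tower}
There are increasing finite groups $\Lambda_k\ge K_{k+1}$ with union $\Lambda$, injective $\Lambda_k$-equivariant homomorphisms $f_k:\mathbb H_k\to\mathbb H_{k+1}$, and $\Lambda$-equivariant automorphisms $\phi_k$ of $N$, together with finite sets $\mc F_k\subset\C\mathbb H_k$, having the following properties. Write $\Theta_k=\phi_0\cdots\phi_{k-1}$.
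\begin{enumerate}
\item The map $f_k$ fixes $W_k$, sends $F(T_k)$ into $F(T_{k+1})$, and satisfies $|f_k(g)|_{X_{k+1}}\le\frac{\ell_{k+1}}{\ell_k}|g|_{X_k}$.
\item For all $a\in\C\mathbb H_k$ we have $\|\phi_k(f_k(a))-a\|_2\le4\cdot2^{-k}(\mc E_k(a)/\ell_k)^{1/2}$.
\item For each $a\in\mc F_k$ there is $b\in\mc F_{k+1}$ with $\|\phi_k(b)-a\|_2\le2^{-k}$ and $\mc E_{k+1}(b)/\ell_{k+1}\le\mc E_k(a)/\ell_k$.
\item If $x\in W_k$ is among the first $k$ letters of $X$, then $\|\Theta_k(a)-x\|_2\le2^{-k}$ for some $a\in\mc F_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $\Lambda_0=K_1$ and $\mc F_0=\emptyset$. Given $\Lambda_k$ and $\mc F_k$, we apply \S\ref{sec:flow} twice. Each time $W$ consists of all the letters outside $Y\sqcup Z$, and the graph comes from Lemma \ref{lem:graph}. In both steps we will have $p/(p-q)\le2n_{k+1}$.

\smallskip
\emph{First step.} Take $Z=X_k$ and $Y=X_{k+1}\sqcup Z_k$. The set $Y$ consists of $b_kn_k+1$ copies of $\Lambda/K_{k+1}$. Take $L=1$ and $\Lambda'=\Lambda_k$, so that $p=b_kn_k+1$ and $q=p-1$. Choose $r$ with $\kappa^r\le4^{-k}/\ell_k$. Then choose $\Delta\ge4r+4$ so that Lemma \ref{lem:inverse} applies to every $a\in\mc F_k$ with $\varepsilon=2^{-k-1}$. Call the resulting maps $f'$ and $\phi'$, and the resulting set of approximants $\mc F'$.

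Elements $a\in\C\mathbb H_k$ contain no letters of $Y$. So Lemma \ref{lem:displace} gives
\[
\|\phi'(f'(a))-a\|_2\le2\cdot2^{-k}(\mc E_k(a)/\ell_k)^{1/2}.
\]
Passing from $a$ to $f'(a)$, or to its approximant in $\mc F'$, gives an element whose $Y$-energy is at most $\beta_k\mc E_k(a)$. Choose a finite group $\Lambda''\ge\Lambda_k$ so large that all the letters of $Y$ occurring in $f'(T_k)$ and in $\mc F'$ are represented by elements of $\Lambda''$.

\smallskip
\emph{Second step.} Take $Z=Z_k$, $Y=X_{k+1}$, $L=L_k$ and $\Lambda'=\Lambda''$. Now $p=n_{k+1}L_k$ and $p-q=L_k$. Choose $r$ with $\kappa^r\le1/L_k$. Then choose $\Delta\ge4r+4$ so that Lemma \ref{lem:inverse} applies to all of $\mc F'$ with $\varepsilon=2^{-k-1}$. Call the resulting maps $f''$ and $\phi''$, and the new approximants $\mc F''$. By Lemma \ref{lem:displace},
\[
\|\phi''(f''f'(a))-f'(a)\|_2^2\le4\beta_k\mc E_k(a)/L_k=4\cdot4^{-k}\mc E_k(a)/\ell_k .
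\]
In this step energies are multiplied by at most $\beta_kL_k$.

\smallskip
Put $f_k=f''f'|_{\mathbb H_k}$ and $\phi_k=\phi'\phi''$. The automorphism $\Theta_{k+1}$ maps $L(F(W_{k+1}\sqcup X_{k+1}))$ onto itself. So we can form $\mc F_{k+1}$ by adding to $\mc F''$ finitely many elements of $\C F(W_{k+1}\sqcup X_{k+1})$ which give (4) at stage $k+1$. Finally, choose a finite group $\Lambda_{k+1}$ containing $\Lambda''$, $K_{k+2}$ and the $k$-th element of $\Lambda$, and so large that $f_k(T_k)$ and $\mc F_{k+1}$ lie in $\C\mathbb H_{k+1}$.

The map $f_k$ is injective by Lemma \ref{lem:displace}. It multiplies lengths by at most the product of the two values of $p$, which is at most $\beta_k^2L_k=\ell_{k+1}/\ell_k$. This gives (1), and (2) and (3) follow by combining the estimates of the two steps.
\end{proof}

\subsection{Passing to the limit}
Let $\Omega=\varinjlim(F(T_k),f_k)$. The actions of the $\Lambda_k$ are compatible, so $\Lambda$ acts on $\Omega$. We define
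\[
G=\Omega\rtimes\Lambda=\bigcup_kG_k,\qquad G_k=F(T_k)\rtimes\Lambda_k,\qquad Q=LG .
\]
The group $G$ contains non-abelian free groups, so $Q$ is not amenable.

\begin{theorem}\label{thm:absorb}
There is an isomorphism $Q*L\Z\cong L\Lambda*L\Z$ which is the identity on $L\Lambda$. In particular, $Q$ is a II$_1$ factor and $Q*L\Z\cong L(\F_2)$.
\end{theorem}

\begin{proof}
Let $\mathbb H=\varinjlim(\mathbb H_k,f_k)=\Omega*F(X)$. For $a\in\C\mathbb H_k$, write $a^{(j)}$ for its image in $\C\mathbb H_j$, $j\ge k$. By (1), the ratio $\mc E_j(a^{(j)})/\ell_j$ is non-increasing. By (2), the sequence $\Theta_j(a^{(j)})$ therefore converges in $L^2$ to a limit $\pi(a)$, and
\begin{equation}\label{eq:tail}
\|\pi(a)-\Theta_k(a)\|_2\le8\cdot2^{-k}(\mc E_k(a)/\ell_k)^{1/2}.
\end{equation}
On $\mathbb H$, the map $\pi$ is a $\Lambda$-equivariant homomorphism into $U(N)$. It preserves the trace because the $f_k$ are injective. So it extends to an embedding $\pi:L\mathbb H\to N$.

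We show that $\pi$ is onto. Let $x\in X$. For large $j$, (4) provides $a_j\in\mc F_j$ with $\|\Theta_j(a_j)-x\|_2\le2^{-j}$. Repeated use of (3) gives $a_k\in\mc F_k$ for all $k\ge j$ with
\[
\|\Theta_k(a_k)-x\|_2\le3\cdot2^{-j},\qquad\mc E_k(a_k)/\ell_k\le\mc E_j(a_j)/\ell_j .
\]
By \eqref{eq:tail}, $\|\pi(a_k)-\Theta_k(a_k)\|_2\to0$ as $k\to\infty$. So $x$ is within $3\cdot2^{-j}$ of the range of $\pi$ for every large $j$, and hence belongs to it.

Taking crossed products, we obtain an isomorphism
\begin{equation}\label{eq:absorb}
Q*_{L\Lambda}(N\rtimes\Lambda)\cong N\rtimes\Lambda
\end{equation}
which is the identity on $L\Lambda$. Applying one Borel function to every letter identifies $N$ equivariantly with $\Gamma(\ell^2_\R(X))$. The $\Lambda$-dimension of $\ell^2_\R(X)$ is at most $1$. By comparison of projections in the real II$_1$ factor generated by $\Lambda$, there is an orthogonal representation $H$ with $\ell^2_\R(X)\oplus H\cong\ell^2_\R(\Lambda)$.

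Take the free product of both sides of \eqref{eq:absorb} with $\Gamma(H)\rtimes\Lambda$ over $L\Lambda$. This replaces $N\rtimes\Lambda$ by $\Gamma(\ell^2_\R(\Lambda))\rtimes\Lambda=L\Lambda*L\Z$, and proves the first assertion. The rest follows because $L\Lambda$ has trivial relative commutant in $L\Lambda*L\Z$, and $\mc R*L\Z\cong L(\F_2)$.
\end{proof}

\section{Entropy}\label{sec:entropy}

\subsection{Background}
We recall the 1-bounded entropy $h$ of \cite{jung,hayes} in the case of a group algebra. Let $E\subset G$ be finite and $\delta>0$. An \emph{$(E,\delta)$-microstate} is a map $\rho:G\to U(m)$ such that $\|\rho(gg')-\rho(g)\rho(g')\|_2<\delta$ and $|\tr\rho(g)-\tau(g)|<\delta$ for $g,g'\in E$. Let $F\subset G$ be finite. Two microstates are \emph{$(F,\varepsilon)$-separated} if any two of their unitary conjugates differ by at least $\varepsilon$ in $\|\cdot\|_2$ at some point of $F$. If $\nu_m(F,\varepsilon;E,\delta)$ is the largest size of a separated family, then
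\[
h(LG)=\sup_{F,\varepsilon}\ \inf_{E,\delta}\ \limsup_{m\to\infty}\ m^{-2}\log\nu_m(F,\varepsilon;E,\delta).
\]
We need three facts.
\begin{enumerate}
\item[(a)] The number $h(M)$ is an isomorphism invariant, and it is infinite for free group factors \cite{jung,hayes}.
\item[(b)] For a II$_1$ factor, $h(M^t)=t^{-2}h(M)$ \cite{hjk1}.
\item[(c)] Every non-amenable subfactor of $L(\F_2)$ has $h>0$. This is due to Hayes \cite{hayes:pt}, together with \cite{bc,boc}; see \cite{hjk2}.
\end{enumerate}

\subsection{A packing argument}
The idea is Shannon's. If the microstates on $F$ can be recovered from noisy copies of a few matrices, then the capacity of the noisy channel bounds their number.

\begin{theorem}\label{thm:entropy}
We have $h(Q)\le\liminf_kd_k\log\ell_k<\infty$.
\end{theorem}

\begin{proof}
Finiteness follows from \eqref{eq:dk} and \eqref{eq:lk}. Fix $F$ and $0<\varepsilon<1$. By Proposition \ref{prop:tower}(1) there is $C_F\ge1$ such that, for all large $k$, each element of $F$ has the form $x\lambda$ with $\lambda\in\Lambda_k$ and $x\in F(T_k)$ of length at most $C_F\ell_k$. Fix such a $k$, and put $K=K_k$, $n=n_k$ and $\theta=\varepsilon/(20\sqrt{C_F\ell_k})$.

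Let $\rho_0:\Lambda_k\to U(m)$ be a multiple of the regular representation plus a trivial representation of dimension less than $|\Lambda_k|$. Let $\mc C=\rho_0(K)'$, so that $\dim\mc C\sim m^2/|K|$. The group $G_k$ is obtained from $\Lambda_k$ by freely adjoining the $n$ letters $(K,i)$, which commute with $K$. So each $b\in U(\mc C)^n$ defines a representation $\rho_b$ of $G_k$ extending $\rho_0$.

Suppose that $(E,\delta)$ is sufficiently fine and $m$ is large. Then every microstate can be conjugated so that it is close to $\rho_0$ on $\Lambda_k$. Averaging the images of the $n$ letters over $K$ and taking unitary parts, we find $b$ such that $\rho_b$ is as close as we like to the conjugated microstate on any given finite subset of $G_k$. We require in particular that they be within $\varepsilon/10$ on $F$.

Let $\xi_1^0,\dots,\xi_n^0$ be independent normalized Ginibre matrices, and let
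\[
\xi_i=|K|^{-1/2}\sum_{g\in K}\Ad\rho_0(g)(\xi_i^0).
\]
Then $\xi=(\xi_i)$ is a Gaussian vector in $\mc C^n$ with density proportional to $\exp(-m^2\|y\|^2/|K|)$, where $\|y\|^2=\sum\|y_i\|_2^2$. Let $\pol$ be a measurable choice of unitary polar part in $\mc C$, and put $b'=\pol(b+\theta\xi)$ coordinatewise. Since $\xi_ib_i^*$ has the same law as $\xi_i$, the tuple $b'$ has the law of $(\pol(1+\theta\xi_i)b_i)_i$.

Consider a sequence of tuples $b$ for which $\tr\rho_b\to\tau$ on $G_k$. By asymptotic freeness \cite{voi:free}, the matrices $\Ad\rho_b(g)(\xi_i)$, indexed by $gK\in G_k/K$ and $i\in[n]$, converge in probability to a free circular family. If $c$ is circular, then $v=\pol(1+\theta c)$ has real trace and $\|v-1\|\le4\theta$. So $\tau(v)\ge1-8\theta^2$.

For a reduced word $x\in F(T_k)$, the matrix $\rho_{b'}(x)\rho_b(x)^*$ is a product of $|x|$ conjugates of the matrices $\pol(1+\theta\xi_i)^{\pm1}$. Their indices $(gK,i)$ are distinct, since they label the edges of a geodesic in the Cayley tree of $F(T_k)$. Hence, in probability,
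\[
\|\rho_{b'}(x)-\rho_b(x)\|_2^2\longrightarrow2-2\tau(v)^{|x|}\le16\theta^2|x| .
\]
For the words coming from $F$, the right side is at most $(\varepsilon/5)^2$.

This holds along every such sequence. So for $(E,\delta)$ fine enough and $m$ large, and for every tuple $b$ obtained from a microstate, the vector $b+\theta\xi$ lies with probability at least $\frac12$ in the set
\[
\mc U_b=\big\{y\in\mc C^n:\ \|y\|^2\le4n,\ \ \|\rho_{\pol(y)}(g)-\rho_b(g)\|_2<\varepsilon/4\ \text{ for }g\in F\big\}.
\]
The sets $\mc U_b$ coming from an $(F,\varepsilon)$-separated family are disjoint. On the ball $\|y\|^2\le4n$, the density of $b+\theta\xi$ is at most $\theta^{-2n\dim\mc C}e^{4nm^2/|K|}$ times the density of $\xi$. Therefore
\[
\nu_m(F,\varepsilon;E,\delta)\le2\,\theta^{-2n\dim\mc C}e^{4nm^2/|K|}.
\]
Thus the contribution of $(F,\varepsilon)$ to $h(Q)$ is at most $d_k\big(\log\ell_k+\log(400C_F/\varepsilon^2)+4\big)$. Now let $k\to\infty$, so that $d_k\to0$.
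\end{proof}

\subsection{Application: Popa's free flip problem}

\begin{theorem}\label{thm:main}
For $t\ge4$ let $P_t=Q^t$. The $P_t$ are pairwise non-isomorphic non-amenable II$_1$ factors, and none of them is a free group factor. For each $t$ there is a continuous action $\alpha$ of $SO(2)$ on $P_t*P_t$ such that $\alpha_{\pi/2}$ is the flip.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:absorb}, $Q$ is a non-amenable subfactor of $L(\F_2)$. So $0<h(Q)<\infty$ by (c) and Theorem \ref{thm:entropy}. The first assertion now follows from (a) and (b).

Let $s=t/2\ge2$. The rescaling formula of Dykema and R\u adulescu \cite{dr} gives $Q^s*L\Z\cong(Q*L(\F_{s^2}))^s$. By Theorem \ref{thm:absorb} and the formulas for interpolated free group factors \cite{dykema:ifg},
\[
Q*L(\F_{s^2})\cong Q*L\Z*L(\F_{s^2-1})\cong L(\F_{s^2+1}),\qquad L(\F_{s^2+1})^s\cong L(\F_2).
\]
So Proposition \ref{prop:flip} applies to $Q^s$, and $M_2(Q^s)=P_t$.
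\end{proof}

\begin{remark}
By Theorem \ref{thm:three}, no rotation of $P_t$ satisfies the Euler relations. Two related questions are left open here. We have not considered the s-malleable form of Popa's question, in which one also asks for a period two automorphism that fixes the first copy and reverses the flow. We also do not know whether every factor with a rotation is a free factor of $L(\F_\infty)$.
\end{remark}

\end{document}
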